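\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,cite}

\newtheorem{problem}{Problem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\DeclareMathOperator{\HS}{HS}
\DeclareMathOperator{\SP}{SP}
\newcommand{\push}{\mathsf{push}}
\newcommand{\pop}{\mathsf{pop}}
\newcommand{\wait}{\mathsf{wait}}

\begin{document}

\title[Quasi-identities of finite semirings]{Quasi-identities of finite additively idempotent semirings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether a finite additively idempotent semiring has a finite basis of quasi-identities. The finite additively idempotent semirings with such a basis do not even form a recursively enumerable set. The proof rests on a second undecidability result, which concerns large cliques in relations recognized by finite automata.
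\end{abstract}

\maketitle

\section{Introduction and summary}

An \emph{additively idempotent semiring} (\emph{ai-semiring}) is an algebra $(S,+,\cdot)$ with a semilattice addition and an associative multiplication which distributes over addition on both sides. It is ordered by the rule
$$a\le b\iff a+b=b.$$
Examples are Boolean matrices under the usual operations and the Brandt semigroup $B_2$ with its natural semilattice operation.

An algebra is \emph{finitely based} if its identities follow from finitely many of them. Jackson, Ren, and Zhao~\cite{Jackson-22} found many finite ai-semirings without this property and asked, in particular, which finite naturally semilattice-ordered inverse semigroups have it. The combinatorial case was settled by Gusev and Volkov~\cite{Gusev-23} together with Shaprynski\u\i~\cite{Shaprynskii-26}, who found a finite basis for $B_2$. A full answer has since been given by Shao and Yue~\cite{Shao-26}.

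A part of that answer is really a statement about quasi-identities. A \emph{quasi-identity} is an implication
$$\mathbf p_1\approx\mathbf q_1\ \&\ \dots\ \&\ \mathbf p_n\approx\mathbf q_n\ \rightarrow\ \mathbf p\approx\mathbf q,$$
and an algebra is \emph{finitely q-based} if its quasi-identities follow from finitely many of them. The flat semiring of a finite group $G$ is finitely based exactly when $G$ is finitely q-based~\cite{Jackson-08}, that is, when all Sylow subgroups of $G$ are abelian~\cite{Olshanskii-74}. One would like to have a criterion of this kind for the quasi-identities of ai-semirings themselves. The least that a criterion should provide is an algorithm. For identities of arbitrary finite algebras, McKenzie~\cite{McKenzie-96} proved that no algorithm exists, solving a problem of Tarski. Je\v zek, Mar\'oti, and McKenzie posed the parallel question.

\begin{problem}[{\!\cite{Jezek-02}}]
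\label{problem}
Can one decide, given a finite algebra, whether it is finitely q-based?
\end{problem}

In the presence of a semilattice operation, quasi-identities are known to behave better than identities. The flat digraph algebras, one of which plays a major role in McKenzie's proof, are all finitely q-based~\cite{Jezek-05}. By a theorem of Mar\'oti and McKenzie~\cite{Maroti-04}, every finite ai-semiring embeds into a finitely q-based finite ai-semiring. Thus inherently nonfinitely based algebras, on which McKenzie's proof depends, have no counterpart here. Nevertheless, the answer to Problem~\ref{problem} is negative already for ai-semirings. This is our main result.

\begin{theorem}
\label{main1}
There is an algorithm which, given a Turing machine $\mathcal T$, constructs a finite ai-semiring $S(\mathcal T)$ such that
\begin{itemize}
\item[1)] if $\mathcal T$ does not halt then $S(\mathcal T)$ is finitely q-based;
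\item[2)] if $\mathcal T$ halts then $S(\mathcal T)$ is not finitely q-based.
\end{itemize}
Hence the set of finitely q-based finite ai-semirings is not recursively enumerable. In particular, it is undecidable.
\end{theorem}

Here and below, halting means halting on the blank tape. Note that the finite basis appears when the machine runs forever, while for identities in~\cite{McKenzie-96} it appears when the machine halts. Theorem~\ref{main1} makes no claim about the identities of $S(\mathcal T)$.

The proof passes through a question on finite automata. Let $\Lambda$ be a finite alphabet. We identify a pair of words of the same length over $\Lambda$ with a word over $\Lambda\times\Lambda$. A set $R$ of such pairs is a \emph{regular relation} if it is a regular language. A \emph{clique of size} $n$ in $R$ is a sequence $\mathbf v_1,\dots,\mathbf v_n$ of nonempty words of the same length with $(\mathbf v_i,\mathbf v_j)\in R$ for all $i<j$.

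\begin{theorem}
\label{main2}
There is an algorithm which, given a Turing machine $\mathcal T$, constructs a regular relation that has cliques of all finite sizes if and only if $\mathcal T$ does not halt.
\end{theorem}

This contrasts with the decidability of the existence of an infinite clique in an automatic graph~\cite{Rubin-08}. A subsequence of a clique is a clique, so one cannot simply list consecutive configurations of a machine. Instead we make every clique contain a whole computation at some place in its words.

We use the syntactic semirings of Pol\'ak~\cite{Polak-01} and the theorem of Mar\'oti and McKenzie. The idea of letting different coordinates of a direct power check different parts of one term is taken from~\cite{McKenzie-96}. Theorem~\ref{main2} is proved in Section~\ref{cliques} and Theorem~\ref{main1} in Section~\ref{semirings}.

\section{Proof of Theorem~\ref{main2}}
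\label{cliques}

We may assume that $\mathcal T$ is deterministic and works on a one-way infinite tape which it never leaves. We write its configurations in the usual way as words over an alphabet $\Delta$, padded by any number of blanks. The initial configurations form a regular language. The pairs of configurations of equal length, one of which follows from the other in one step, form a regular relation.

Put $\Lambda=\Delta\cup\{\push,\pop,\wait\}$. The three new letters are called \emph{moves}, and the moves $\push$ and $\pop$ are called \emph{active}. A \emph{track} is a product of \emph{blocks}, each consisting of a move followed by a word over $\Delta$, the \emph{record} of the block. Let $R$ consist of all pairs $(\mathbf v,\mathbf v')$ of tracks of equal length which have their moves in the same positions and satisfy the following conditions.
\begin{itemize}
\item[R1)] In each of the two tracks the active moves form a word from $\push\,(\pop\ \push)^*$.
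\item[R2)] In every block where $\mathbf v'$ is active, $\mathbf v$ pops.
\item[R3)] If one of the tracks has made exactly one active move up to and including some block, then its record in this block is an initial configuration.
\item[R4)] Suppose that the last active move of $\mathbf v$ up to and including some block is $\push$, and that the preceding active move of $\mathbf v$ was made in a block where $\mathbf v'$ pushes. Then, in the given block, the record of $\mathbf v$ follows from that of $\mathbf v'$ in one step.
\end{itemize}
Each condition can be checked by a finite automaton, so $R$ is regular.

Suppose that $\mathcal T$ does not halt. Let $\mathbf c_0,\dots,\mathbf c_{n-1}$ be its first $n$ configurations, padded to a common length. Run a binary counter with the digits $1,\dots,n$ from $0$ to $2^n-1$, the digit $1$ being the lowest. Each increment gives one block of the tracks $\mathbf v_1,\dots,\mathbf v_n$. If it sets the digit $i$ to one, then $\mathbf v_i$ pushes, the tracks with smaller numbers pop, and the others wait. The record of $\mathbf v_j$ in this block is $\mathbf c_d$, where $d$ is the number of ones above the digit $j$ after the increment.

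The conditions R1) and R2) clearly hold for $(\mathbf v_i,\mathbf v_j)$ with $i<j$. In the situation of R3), no digit above the given one has been set yet, so $d=0$. In the situation of R4), no digit above $i$ has changed since the indicated push of $\mathbf v_j$. So the digit $j$ is one and all digits strictly between $i$ and $j$ are zero. Hence the records of $\mathbf v_j$ and $\mathbf v_i$ are $\mathbf c_d$ and $\mathbf c_{d+1}$ for some $d$. We have obtained a clique of size $n$.

Conversely, let $\mathbf v_1,\dots,\mathbf v_n$ be a clique with $n\ge2$. Let $t_n$ be the first block where $\mathbf v_n$ is active. By R1), $\mathbf v_n$ pushes there. Suppose that $\mathbf v_{i+1}$ pushes in the block $t_{i+1}$. By R2), $\mathbf v_i$ pops in this block. By R1), $\mathbf v_i$ makes another active move, and the next one is $\push$. Let $t_i$ be its block.

In the blocks $t$ with $t_{i+1}<t\le t_i$ the track $\mathbf v_i$ does not pop, so all $\mathbf v_j$ with $j>i$ wait. Therefore no track $\mathbf v_j$ is active in a block $t$ with $t_j<t\le t_1$. In the block $t_1$, the condition R3) applies to $\mathbf v_n$ and R4) applies to every pair $(\mathbf v_i,\mathbf v_{i+1})$. Thus $\mathcal T$ makes at least $n-1$ steps. This proves Theorem~\ref{main2}.

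\section{Proof of Theorem~\ref{main1}}
\label{semirings}

Fix a regular relation $R$ over $\Lambda$. We will construct a finite ai-semiring which is finitely q-based if and only if $R$ has cliques of all sizes. The plan is as follows. We build three semirings $C$, $A$, and $M$, where $A$ maps onto $C$. Membership in our quasivariety comes down to lifting homomorphisms onto $C$ to homomorphisms into $A$. Lifting can be obstructed by a chain of $n$ inequalities. The semiring $M$ is arranged so that a clique of size $n$ replaces such a chain with a single inequality, and so that in general nothing but a clique can do this.

\subsection*{The semirings $C$ and $M$}

The two semirings are defined in parallel. The \emph{control letters} are the elements of
$$Y=\Lambda\cup\{\mathsf n,\mathsf f,\mathsf k_0,\mathsf k_1,\mathsf k_2,\mathsf q\}.$$
For $C$ there is one \emph{cell letter} $\mathsf x$. For $M$ there are four cell letters $\mathsf x_{i_1i_2}$ with $i_1,i_2\in\{0,1\}$, and $i_r$ is called the $r$th \emph{index}. Control and cell letters are called \emph{dense}. The \emph{kind} of a control letter is the letter itself, and the kind of a cell letter is $\mathsf x$. The alphabet $\Sigma$ consists of the dense letters and one more letter $\mathsf s$. For $M$ let $G=\{\mathsf k_0,\mathsf k_1,\mathsf k_2\}^*$. For $C$ let $G$ consist of the empty word.

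The \emph{short words} for $C$ are the squares of dense letters. The short words for $M$ are
$$cc\,\mathbf g,\qquad xx',\qquad xx'\mathsf k_r\mathbf g,\qquad\mathsf s,\qquad\mathsf s\mathsf k_0\mathbf g,$$
where $c\in Y$, $\mathbf g\in G$, $x$ and $x'$ are cell letters, and in the third expression either $r=0$ or $x$ and $x'$ have the same $r$th index.

The only \emph{key} for $C$ is $\mathsf s$. To define keys for $M$, consider a word
$$\mathsf s\,x_0\,\mathbf w_1\cdots\mathbf w_T\,\mathsf f\qquad(T\ge1),$$
where $x_0$ is a cell letter and each $\mathbf w_t$ is a \emph{sweep}, that is, a word $\mathsf n\lambda_1x_1\cdots\lambda_jx_j$ with $\lambda_i\in\Lambda$ and cell letters $x_i$. For $r=1,2$, the $r$th \emph{mark} of a sweep is the first occurrence in it of a cell letter whose $r$th index differs from that of $x_0$. The word is a key if
\begin{itemize}
\item[K1)] every sweep has both marks;
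\item[K2)] the relative position of the two marks (before, equal, or after) is the same in all sweeps;
\item[K3)] if the first mark comes before the second then $(\mathbf v_1,\mathbf v_2)\in R$, where the $t$th letter of $\mathbf v_r$ is the letter just before the $r$th mark of $\mathbf w_t$.
\end{itemize}
A word is \emph{unlocked} if it has a key as a prefix.

The short words and the keys form regular languages. So we can compute a congruence $\sim$ of finite index on $\Sigma^+$ with two properties. First, the set of short words and the set of unlocked words are unions of classes. Second, equivalent words have the same last two letters, and a letter is equivalent only to itself. Let $d$ bound the index of $\sim$ for both $C$ and $M$. Number the kinds by $1,\dots,\ell$ so that $\mathsf q$ has the number $\ell$, and choose $m$ with
$$m>2\ell,\qquad m^2>d.$$

Let $N$ be the ai-semiring of all Boolean $m\times m$ matrices, with the matrix units $e_{ij}$ and the all-ones matrix $J$. We regard the matrices as additional letters and put $\Gamma=\Sigma\cup N$. From now on, words are words over $\Gamma$, and a \emph{polynomial} is a finite nonempty set of nonempty words. The polynomials form the free ai-semiring over $\Gamma$. Define a homomorphism $\nu$ from it onto $N$ as follows:
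\begin{itemize}
\item $\nu(y)=y$ for $y\in N$;
\item $\nu(\mathsf s)$ has ones in the first column and zeros elsewhere;
\item if $a$ is a dense letter whose kind has the number $k$, then the entry $(i,j)$ of $\nu(a)$ is zero exactly when $i-j\in\{0,\dots,k-1\}$ modulo $m$.
\end{itemize}
We call $\nu(\mathbf p)$ the \emph{type} of $\mathbf p$. Words of type $0$ are called \emph{null}. The following facts are immediate.
\begin{itemize}
\item[T1)] The type of a dense letter of number $k$ has exactly $k$ zeros, and at least two ones, in each row and each column. Multiplying a nonnull word by a dense letter gives a nonnull word.
\item[T2)] A product of two or more dense letters has type $J$. The type of a word over $\Sigma$ is determined by its $\sim$-class.
\item[T3)] If a word begins with $\mathsf s$ then the nonzero columns of its type contain no zeros. If it begins with a dense letter of number $k$ then they contain at most $k$ zeros each.
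\end{itemize}

For $M$ put $I=N$. For $C$ let $I$ be the set of matrices which vanish outside the first column. A word is \emph{admissible} if it is short, or null, or unlocked with type in $I$. A polynomial is admissible if all its words are. A \emph{context} is a pair $(\mathbf a,\mathbf b)$ of possibly empty words, and $\mathbf p$ is \emph{admissible in} this context if $\mathbf a\mathbf p\mathbf b$ is admissible.

Call two polynomials equivalent if they are admissible in the same contexts. This is a congruence, and the quotient is the syntactic semiring~\cite{Polak-01} of the language of admissible words. The language is regular, so the quotient is finite and computable. The two quotients are $C$ and $M$. We let $U$ stand for either of them and write $[\mathbf p]$ for the class of $\mathbf p$. Note that $[\mathbf p]\le[\mathbf p']$ means that $\mathbf p$ is admissible in every context in which $\mathbf p'$ is. Put $0=[0]$ and $\tau=[\mathsf{qq}]$.

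\begin{lemma}
\label{basic}
\textup{1)} The map $\nu$ induces a homomorphism of $U$ onto $N$, and $0$ is the only element of type $0$. For $y\in N$, the element $[y]$ is the greatest one of type at most $y$.

\textup{2)} If $\mathsf{qq}$ is admissible in $(\mathbf a,\mathbf b)$, then either all polynomials are admissible in this context, or $\mathbf a$ is empty and $\mathbf b\in G$. Consequently, $[\mathbf p]\le\tau$ if and only if $\mathbf p\mathbf g$ is admissible for all $\mathbf g\in G$.
\end{lemma}
\begin{proof}
1) The entry $(i,j)$ of $\nu(\mathbf p)$ is zero if and only if $e_{1i}\mathbf pe_{j1}$ is admissible. So equivalent polynomials have the same type. Null words are admissible in all contexts. The word $\mathbf ay\mathbf b$ is admissible only if it is null, or $\mathbf a$ is unlocked and the type of the word lies in $I$. Both conditions pass to every word of type at most $y$ in place of $y$.

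2) Keys do not contain $\mathsf q$, and $\nu(\mathsf{qq})=J$. So if $\mathbf a\,\mathsf{qq}\,\mathbf b$ is admissible but not short, then $\mathbf aJ\mathbf b$ is admissible and 1) applies. The short words containing $\mathsf q$ are the words $\mathsf{qq}\,\mathbf g$ with $\mathbf g\in G$.
\end{proof}

The matrices are present because the signature has no constants. The next two lemmas will let us recognize the letters in an arbitrary quotient of a subsemiring of $U$.

\begin{lemma}
\label{factor}
Let $\psi$ be a homomorphism of a finite ai-semiring $B$ onto $N$, and let $z$ be the greatest element of $\psi^{-1}(0)$. There is $\sigma\in B$ with $\psi(\sigma)=J$ such that every homomorphism $\varphi$ defined on $B$ satisfies $\varphi(\sigma)\le\varphi(z)$ or $\ker\varphi\subseteq\ker\psi$.
\end{lemma}
\begin{proof}
Take $\omega\in\psi^{-1}(J)$, and let $\sigma$ be the product of the elements $\omega b\omega$ over all $b$ with $\psi(b)\ne0$. The set $Z=\{b\mid\varphi(b)\le\varphi(z)\}$ is a multiplicative ideal containing $\psi^{-1}(0)$. If $\sigma\notin Z$ then no factor of $\sigma$ lies in $Z$, so $Z=\psi^{-1}(0)$. In this case $\varphi(b)=\varphi(b')$ implies that $\psi(cbc')$ and $\psi(cb'c')$ vanish simultaneously for all $c,c'\in B$. Choosing $c$ and $c'$ over matrix units, we get $\psi(b)=\psi(b')$.
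\end{proof}

\begin{lemma}
\label{rigid}
If $\psi$ is a homomorphism of a subsemiring $U_0\le U$ onto $N$, then $\psi$ is the composition of $\nu$ with conjugation by a permutation matrix.
\end{lemma}
\begin{proof}
For a polynomial $\mathbf p$, let $\eta(\mathbf p)$ be the set of $\sim$-classes of the words in $\mathbf p\cap\Sigma^+$. This is a homomorphism into the semiring of all subsets of $\Sigma^+/{\sim}$, which has at most $2^d<|N|$ elements. Let $B$ be the semiring of all pairs $([\mathbf p],\eta(\mathbf p))$ with $[\mathbf p]\in U_0$. Regard $\psi$, $\nu$, and $\eta$ as homomorphisms defined on $B$. Let $\mathbf p$ and $\mathbf z$ be polynomials which give the elements $\sigma$ and $z$ of Lemma~\ref{factor}. By cardinality $\ker\eta\not\subseteq\ker\psi$, so $\eta(\mathbf p)\subseteq\eta(\mathbf z)$.

Suppose that $\ker\nu\not\subseteq\ker\psi$. Then also $\nu(\mathbf p)\le\nu(\mathbf z)$. We claim that
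\begin{equation}
\label{square}
[\mathbf p\mathbf p]\le[\mathbf z\mathbf p+\mathbf p\mathbf z].
\end{equation}
Let $\mathbf u,\mathbf w\in\mathbf p$ and let $\mathbf a\mathbf u\mathbf w\mathbf b$ be inadmissible. There are two cases.

\emph{Case}~1: $\mathbf u\in\Sigma^+$. There is $\mathbf u'\in\mathbf z$ with $\mathbf u'\sim\mathbf u$. By T2) and the choice of $\sim$, the word $\mathbf a\mathbf u'\mathbf w\mathbf b$ is inadmissible.

\emph{Case}~2: $\mathbf u$ contains a matrix. No word beginning with $\mathbf a\mathbf u$ is short, and either all or none of these words are unlocked. So such a word is admissible exactly when its type lies in $I$ or in $\{0\}$, respectively. Both sets are closed under sums and under taking smaller elements, and $\nu(\mathbf w)\le\nu(\mathbf z)$. Hence $\mathbf a\mathbf u\mathbf w'\mathbf b$ is inadmissible for some $\mathbf w'\in\mathbf z$.

This proves~(\ref{square}). Applying $\psi$ to it gives $J\le0$, a contradiction. Thus $\psi$ factors through $\nu$. By cardinality, $\nu(U_0)=N$ and the second factor is an automorphism of $N$. An automorphism permutes the matrix units, since they are the atoms of $N$. It preserves the idempotents $e_{ii}$ and the equalities $e_{ij}=e_{ii}e_{ij}e_{jj}$. So it is conjugation by a permutation matrix.
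\end{proof}

\subsection*{The semiring $A$ and obstructions}

In $C$, put
$$\Pi=\{[a]\mid a\text{ is dense}\}\cup\{\tau\},\qquad E=\{\mu\mid0<\mu<\tau\}.$$
All short words for $C$ represent $\tau$. By Lemma~\ref{basic}.2), the elements of $E$ are given by the admissible polynomials which contain a nonnull word but no short word. Their nonnull words begin with $\mathsf s$, and their types lie in $I$.

\begin{lemma}
\label{structure} The following statements hold in $C$.

\textup{1)} If $\mu\not\le\tau$ then $\mu+\tau=[J]$.

\textup{2)} If $a$ is dense and $\mu\le[a]$ then $\mu\in\{0,[a]\}$.

\textup{3)} A product $\mu\mu'$ lies in $\Pi$ if and only if $\mu=\mu'=[a]$ for a dense letter $a$, and then it equals $\tau$.

\textup{4)} The set $D=\Pi\cup\{[y]\mid y\in N\}$ is a subsemiring disjoint from $E$. The sum of two distinct nonzero elements of $D$ does not lie in $\Pi$.
\end{lemma}
\begin{proof}
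1) This follows from Lemma~\ref{basic}.2).

2) Let $\mathbf u$ be a nonnull word with $[\mathbf u]\le[a]$. Then $a\mathbf u$ is admissible, nonnull, and not unlocked. So it is short, and $\mathbf u=a$.

3) By the proof of 2), $[a]$ is not a product. Let $[\mathbf p\mathbf p']=\tau$. Then $\mathbf p\mathbf p'$ is admissible and contains a short word $aa$, so $a\in\mathbf p\cap\mathbf p'$. As above, $a$ is the only nonnull word of $\mathbf p'$. If $\mathbf u\in\mathbf p$ is nonnull, then by T1) the type of $\mathbf ua$ has several nonzero columns. So $\mathbf ua$ is short and $\mathbf u=a$.

4) Let $\mathbf p$ be a polynomial with no word beginning with $\mathsf s$, and suppose that $[\mathbf p]\ne[\nu(\mathbf p)]$. Then $\mathbf p$ is admissible in a context $(\mathbf a,\mathbf b)$ in which the letter $\nu(\mathbf p)$ is not. The word $\mathbf a$ is not unlocked, so $\mathbf a\mathbf p\mathbf b$ consists of null and short words and contains a short one. Hence each of $\mathbf a$ and $\mathbf b$ is empty or a dense letter, and nonnull words of $\mathbf p$ stay nonnull. Therefore the nonnull words of $\mathbf p$ are all short or all equal to the same dense letter.

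Thus $D$ is the set of classes of such polynomials $\mathbf p$, and it is a subsemiring. The only nonzero element of $D$ below $\tau$ is $\tau$. Together with 2), this gives the remaining assertions.
\end{proof}

Define
$$A=\{(\mu,\mu)\mid\mu\in\Pi\}\cup\{(\mu,[\nu(\mu)])\mid\mu\in C,\ \mu\ne[c]\text{ for all }c\in Y\}.$$
In other words, $A$ consists of the pairs in $C\times D$ whose entries have the same type, and are equal whenever the second entry lies in $\Pi$ or the first one is $[c]$ with $c\in Y$. By Lemma~\ref{structure}, these requirements are preserved by sums and products. So $A$ is a subsemiring of $C\times C$.

Let $h$ be a homomorphism of a finite ai-semiring $B$ onto $C$. A \emph{lift} of $h$ is a homomorphism $B\to A$ whose first component is $h$. We denote by $z$ the greatest element of $h^{-1}(0)$, and by $\bar c$, for $c\in Y$, the greatest element of $h^{-1}([c])$. Given elements $y_1,y'_1,\dots,y_n,y'_n$ of $h^{-1}([\mathsf x])$, put
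$$v_i=z+\sum_{j\le i}(y_j+y'_j),\qquad t_i=z+\sum_{c\in Y}\bar c^{\,2}+v_i^2\qquad(0\le i\le n).$$
The element $t_0$ depends only on $h$, and $h(t_0)=\tau$. The sequence is a \emph{derivation} of length $n$ if
$$y_iy'_i\le t_{i-1}\quad\text{for }i=1,\dots,n.$$
An \emph{obstruction} is a derivation together with an element $b\le t_n$ such that $h(b)\in E$. The length $n=0$ is allowed.

\begin{lemma}
\label{lift}
If $h$ has no obstruction then it has a lift.
\end{lemma}
\begin{proof}
Take a derivation with $v_n$ maximal. Then, for $y,y'\in h^{-1}([\mathsf x])$,
\begin{equation}
\label{closed}
yy'\le t_n\iff y\le v_n\text{ and }y'\le v_n.
\end{equation}
Let $F$ consist of the elements $b$ such that $h(b)=[c]$ for some $c\in Y$, or $h(b)=[\mathsf x]$ and $b\le v_n$, or $h(b)=\tau$ and $b\le t_n$. Put $g(b)=h(b)$ for $b\in F$ and $g(b)=[\nu h(b)]$ otherwise. Then $(h(b),g(b))\in A$ for all $b$.

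The map $\nu g=\nu h$ is a homomorphism, and an element of $D\setminus\Pi$ is determined by its type. By Lemma~\ref{structure}, $g$ is a homomorphism provided that the following hold:
\begin{itemize}
\item $b+b'\in F$ if and only if either $b,b'\in F$ and $h(b)=h(b')$, or one of $b,b'$ lies in $F$ and the other in $h^{-1}(0)$;
\item $bb'\in F$ if and only if $b,b'\in F$ and $h(b)=h(b')=[a]$ for a dense letter $a$.
\end{itemize}
The ``if'' part of the first statement is clear. Its ``only if'' part follows from Lemma~\ref{structure}.2) when $h(b+b')\ne\tau$. When $h(b+b')=\tau$, it holds because no element below $t_n$ is mapped into $E$. The second statement follows from Lemma~\ref{structure}.3), the inequalities $\bar c^{\,2}\le t_n$, and~(\ref{closed}).
\end{proof}

We now examine the other homomorphisms defined on $B$. Let $\varphi$ map $B$ onto $U_0/\theta$, where $U_0\le U$. We say that a polynomial $\mathbf p$ \emph{represents} $b\in B$ if $[\mathbf p]\in U_0$ and the $\theta$-class of $[\mathbf p]$ is $\varphi(b)$. Sums and products of elements are represented by the sums and products of their representing polynomials. An element $b$ is \emph{low} if $\varphi(b)\le\varphi(t_0)$.

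\begin{lemma}
\label{decode}
Suppose that $\ker\varphi\subseteq\ker\nu h$ and that not all elements of $B$ are low. Let $\mathbf p$ and $\mathbf p'$ represent $b$ and $b'$.

\textup{1)} The type of $\mathbf p$ is conjugate to $\nu h(b)$ by a permutation matrix.

\textup{2)} If $b$ is low then $\mathbf p\mathbf g$ is admissible for some $\mathbf g\in G$.

\textup{3)} If $h(b)=h(b')=[a]$ for a dense letter $a$, and $\mathbf p\mathbf p'\mathbf g$ is admissible for some $\mathbf g\in G$, then all nonnull words of $\mathbf p$ and $\mathbf p'$ are letters of kind $a$. In particular, each letter $c\in Y$ represents $\bar c$.

\textup{4)} If $\mathbf p\mathbf g$ is admissible for all $\mathbf g\in G$ then $b$ is low.
\end{lemma}
\begin{proof}
1) The map $\nu h$ factors through $\varphi$ and so induces a homomorphism of $U_0$ onto $N$. Apply Lemma~\ref{rigid}.

2) Let $[\mathbf t]$ be the greatest element of $U_0$ in the $\theta$-class $\varphi(t_0)$. Then $b$ is low if and only if $[\mathbf p]\le[\mathbf t]$. Since not all elements are low, $[\mathbf t]\ne[J]$. So there is a context $(\mathbf a,\mathbf b)$ in which $\mathbf t$ is admissible and $J$ is not. By 1), $\mathbf t$ has type $J$. Hence $\mathbf a$ is not unlocked, and $\mathbf aJ\mathbf b$ is not null. It suffices to show that $\mathbf a$ is empty and $\mathbf b\in G$.

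Let $\mathbf r$ represent $\bar{\mathsf q}$. The polynomial $\mathbf r\mathbf r$ has type $J$ and represents a low element. So there are $\mathbf u,\mathbf w\in\mathbf r$ such that $\mathbf a\mathbf u\mathbf w\mathbf b$ is nonnull and admissible. Every column of $\nu(\mathbf r)$ has $\ell$ zeros. By T3), each of $\mathbf u$ and $\mathbf w$ begins with $\mathsf q$ or with a matrix. Keys contain no such letters, so $\mathbf a\mathbf u\mathbf w\mathbf b$ is not unlocked. Thus it is short, and it equals $\mathsf{qq}\,\mathbf g$ with $\mathbf g\in G$. The two letters $\mathsf q$ are the first letters of $\mathbf u$ and $\mathbf w$, which gives the claim.

3) The types of $\mathbf p$ and $\mathbf p'$ have a zero in each column. By T2) and T3), no nonnull word of $\mathbf p$ or $\mathbf p'$ begins with $\mathsf s$ or is a product of two or more dense letters. These types have no zero rows or columns. So each nonnull word of $\mathbf p$ or $\mathbf p'$ occurs in a nonnull product $\mathbf u\mathbf w$ with $\mathbf u\in\mathbf p$ and $\mathbf w\in\mathbf p'$. The word $\mathbf u\mathbf w\mathbf g$ is then short and consists of dense letters. Hence $\mathbf u$ and $\mathbf w$ are dense letters.

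It follows that all products $\mathbf u\mathbf w$ of nonnull words are nonnull, and each of them begins a short word. So all these letters have the same kind. Counting the zeros in $\nu(\mathbf p)$, we see that this kind is $a$. The last assertion follows from 2), because $\bar c^{\,2}$ is low.

4) By 3), $\mathsf{qq}$ represents a low element, so $\tau\le[\mathbf t]$. Apply Lemma~\ref{basic}.2).
\end{proof}

As usual, $\HS$ denotes homomorphic images of subalgebras, and $\SP$ denotes isomorphic copies of subalgebras of direct products.

\begin{corollary}
\label{not in M}
$C\notin\HS(M)$.
\end{corollary}
\begin{proof}
Otherwise apply Lemma~\ref{decode} with $B=C$, the identity map $h$, and an isomorphism $\varphi$ onto a quotient of a subsemiring of $M$. The element $\tau[\mathsf k_0]=\bar{\mathsf q}^{\,2}\bar{\mathsf k}_0$ is represented by $\mathsf{qqk}_0$, so it is low by item~4). This means that $\tau[\mathsf k_0]\le\tau$ in $C$. But $\mathsf{qqk}_0$ is not admissible for $C$.
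\end{proof}

\subsection*{The quasivariety}

Let $\mathcal K$ be the finite set $\HS(C)\cup\HS(M)$, taken up to isomorphism. Define
$$S_R=A\times\prod_{K\in\mathcal K\setminus\{C\}}K,\qquad\mathcal Q=\SP(S_R).$$
The semiring $S_R$ is computable from $R$, and $\mathcal Q$ is the class of models of its quasi-identities. Every finite ai-semiring has a one-element subsemiring, so each factor embeds into $S_R$. Hence an ai-semiring lies in $\mathcal Q$ if and only if its points are separated by homomorphisms into $A$ and into members of $\mathcal K\setminus\{C\}$. Note that $M\in\mathcal Q$ and $\mathcal Q\subseteq\SP(\mathcal K)$.

Let $h$ map a finite ai-semiring $B$ onto $C$, and let $u$ be the greatest element with $h(u)\le\tau$. We call $h$ \emph{essential} if there is $u^*>u$ such that $u^*\le u+w$ for all $w\not\le u$.

By the definition of $C$, any two distinct elements of $C$ are distinguished by a context. Therefore, if $h(w)\ne h(w')$, there is a map $\pi(y)=ayb$, where $a,b\in B$ may be absent, such that
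\begin{equation}
\label{separate}
\text{exactly one of }\pi(w),\ \pi(w')\text{ is below }u.
\end{equation}

\begin{lemma}
\label{outside}
If $h$ is essential and has an obstruction then $B\notin\mathcal Q$.
\end{lemma}
\begin{proof}
First let $g$ be any homomorphism with $g(u)\ne g(u^*)$. We claim that $\ker g\subseteq\ker h$. Otherwise~(\ref{separate}) gives $w\le u$ and $w'\not\le u$ with $g(w)=g(w')$. Then $g(u)=g(u+w')\ge g(u^*)\ge g(u)$, a contradiction.

Suppose that $B\in\mathcal Q$, and let $g$ separate $u$ from $u^*$ and map $B$ into $A$ or into some $K\in\mathcal K\setminus\{C\}$. In the latter case $C\in\HS(K)$. This is impossible by cardinality if $K\in\HS(C)$, and by Corollary~\ref{not in M} if $K\in\HS(M)$. So $g=(g_1,g_2)$ maps $B$ into $A$. One of the components separates $u$ from $u^*$, and so its kernel is contained in $\ker h$. Since $|D|<|C|$, this component is $g_1$, and it is the composition of $h$ with an automorphism of $C$.

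Apply Lemma~\ref{decode} to $\varphi=g_1$. It gives $g_1(\bar c)=[c]$ for $c\in Y$ and $g_1(z)=0$. By the definition of $A$, the same holds for $g_2$, so $g_2(t_0)=\tau$. Moreover, $\nu g_2(w)=\nu g_1(w)$ is conjugate to $\nu h(w)$ for every $w\in B$.

Now consider the obstruction. If $g_2(t_{i-1})=\tau$, then $g_2(y_i)g_2(y'_i)$ is a nonzero element of $D$ below $\tau$, so it equals $\tau$. By Lemma~\ref{structure}.3) and comparison of types, $g_2(y_i)=g_2(y'_i)=[\mathsf x]$. Thus, by induction, $g_2(t_n)=\tau$. The final element $b$ of the obstruction therefore satisfies $g_2(b)\in\{0,\tau\}$. But the type of $g_2(b)$ has exactly one nonzero column, a contradiction.
\end{proof}

The next lemma is the place where cliques are used to shorten obstructions.

\begin{lemma}
\label{shorten}
Suppose that $R$ has cliques of all sizes. Let $B\in\SP(\mathcal K)$ be finite, and let a homomorphism $h$ of $B$ onto $C$ have an obstruction. Then $h$ has an obstruction of length $0$.
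\end{lemma}
\begin{proof}
Let $y_1,y'_1,\dots,y_n,y'_n,b$ be an obstruction with $n\ge1$. Take a clique of size $n$, and write its $i$th word as $\lambda_{i1}\cdots\lambda_{iT}$. Let $\sigma$ be given by Lemma~\ref{factor} for $\psi=\nu h$. Put
$$w=b\,y_1\prod_{t=1}^T\bigl(\bar{\mathsf n}\,\bar\lambda_{1t}y_1\,\bar\lambda_{2t}y_2\cdots\bar\lambda_{nt}y_n\bigr)\cdot\bar{\mathsf f}\,\sigma\,b.$$
Since $w$ begins and ends with $b$ and has the nonzero type $\nu h(b)\,J\,\nu h(b)$, we have $h(w)\in E$. It remains to prove that $w\le t_0$. As $B\in\SP(\mathcal K)$, it suffices to show that $w$ is low for every homomorphism $\varphi$ of $B$ onto a semiring $U_0/\theta$ with $U_0\le C$ or $U_0\le M$.

If $\varphi(\sigma)\le\varphi(z)$ then $\varphi(w)\le\varphi(z)\le\varphi(t_0)$. So by Lemma~\ref{factor} we may assume that the hypotheses of Lemma~\ref{decode} hold. Represent each $\bar c$ by $c$. Choose polynomials $\mathbf y_i$, $\mathbf y'_i$, and $\mathbf e$ representing $y_i$, $y'_i$, and $b$, and any polynomial representing $\sigma$. We may delete all null words from them. The type of $\mathbf e$ has a single nonzero column. The element $z$ is represented by null words and can be ignored. These choices give polynomials representing $t_i$ and $w$.

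\emph{Case}~1: $U_0\le C$. We show by induction that all $t_i$ are low. If $t_{i-1}$ is low then so is $y_iy'_i$. By items 2) and 3) of Lemma~\ref{decode}, $\mathbf y_i=\mathbf y'_i=\mathsf x$. Hence $t_i$ is represented by short words and is low by item~4). Thus $b$ is low and $\mathbf e$ is admissible. Its words are not short, because of their types. So they begin with $\mathsf s$ and have types in $I$. The same holds for the nonnull words representing $w$. By Lemma~\ref{decode}.4), $w$ is low.

\emph{Case}~2: $U_0\le M$. For $r=0,1,2$, call an element $a\in B$ $r$-\emph{free} if $a\bar{\mathsf k}_r$ is low. Every element below an $r$-free one is $r$-free. By Lemma~\ref{decode}.4), $t_0$ is $r$-free for all $r$.

We first show by induction that $\mathbf y_i$ and $\mathbf y'_i$ consist of cell letters and that $t_i$ is $0$-free. If $t_{i-1}$ is $0$-free then so is $y_iy'_i$. The first assertion then follows from items 2) and 3) of Lemma~\ref{decode}, and the second one from item~4).

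In particular, $b$ is $0$-free, so $\mathbf e\mathsf k_0\mathbf g$ is admissible for some $\mathbf g\in G$. Keys end with $\mathsf f$, and the only nonempty prefix of a short word whose type has a single nonzero column is $\mathsf s$. Therefore every word of $\mathbf e$ is unlocked or equals $\mathsf s$. We will show that all words representing $w$ are unlocked. Then $w$ is low by Lemma~\ref{decode}.4). Only the words that start with the word $\mathsf s$ of $\mathbf e$ need attention, so assume that $\mathsf s\in\mathbf e$.

Let $r\in\{1,2\}$. The words $\mathsf s\mathsf k_r\mathbf g$ are inadmissible, so $b$ is not $r$-free, and neither is $t_n$. By items 2) and 4) of Lemma~\ref{decode} and the definition of short words, we have the following:
\begin{itemize}
\item $y_iy'_i$ is $r$-free if and only if all letters of $\mathbf y_i\cup\mathbf y'_i$ have the same $r$th index;
\item $t_i$ is $r$-free if and only if all letters of $\bigcup_{j\le i}(\mathbf y_j\cup\mathbf y'_j)$ have the same $r$th index.
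\end{itemize}
Let $j_r$ be the least $j$ such that $t_j$ is not $r$-free. For $i\le j_r$, the element $y_iy'_i\le t_{i-1}$ is $r$-free, so all letters of $\mathbf y_i\cup\mathbf y'_i$ share their $r$th index. This index is the same for $i=1,\dots,j_r-1$ and is different for $i=j_r$.

Thus, however the letters are chosen from the polynomials $\mathbf y_i$, the $r$th mark of every sweep is the letter coming from $y_{j_r}$. This gives K1) and K2). If $j_1<j_2$, the two words in K3) are the $j_1$th and $j_2$th words of the clique. So K3) holds too, and the word begins with a key.
\end{proof}

We need the following theorem of Mar\'oti and McKenzie~\cite{Maroti-04}. \emph{Let $\mathcal L$ be a finite set of finite algebras of finite signature. If the algebras of $\SP(\mathcal L)$ have meet-semidistributive congruence lattices and $\HS(\mathcal L)\subseteq\SP(\mathcal L)$, then $\SP(\mathcal L)$ is finitely axiomatizable.} The congruence lattice of an algebra with a semilattice operation is meet-semidistributive~\cite{Papert-64}. Hence $\SP(\mathcal K)$ has a finite basis of quasi-identities.

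\begin{lemma}
\label{positive}
If $R$ has cliques of all sizes then $S_R$ is finitely q-based.
\end{lemma}
\begin{proof}
Choose $k\ge|C|+2$ so that $\SP(\mathcal K)$ has a basis in $k$ variables. Let $\mathcal Q'$ be the class of ai-semirings whose $k$-generated subsemirings lie in $\mathcal Q$. The $k$-generated free algebra of $\mathcal Q$ is finite, so $\mathcal Q'$ is defined by finitely many quasi-identities. We have $\mathcal Q\subseteq\mathcal Q'\subseteq\SP(\mathcal K)$. In particular, $\mathcal Q'$ is locally finite. So it suffices to prove that every finite $B\in\mathcal Q'$ lies in $\mathcal Q$.

Take a minimal family of homomorphisms of $B$ onto members of $\mathcal K$ which separates the points of $B$. It is enough to show that every member $h$ of this family with the image $C$ has a lift.

First we check that $h$ is essential. By minimality, some two elements are separated by $h$ and by no other member of the family. By~(\ref{separate}), there are $a\le u$ and $a'\not\le u$ on which all the other members agree. Put $u^*=u+a'$. Every other member $f$ satisfies $f(u^*)=f(u+a)=f(u)$. If $w\not\le u$, then $h(u+w)=[J]$ by Lemma~\ref{structure}.1), and $f(u+w)\ge f(u^*)$ for each such $f$. Hence $u+w\ge u^*$, as required.

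Suppose that $h$ has no lift. By Lemmas~\ref{lift} and~\ref{shorten}, there is $w\le t_0$ with $h(w)\in E$. Let $B_0$ be generated by $w$, $u^*$, and the greatest elements of all classes of $\ker h$. These include $z$, $u$, and all $\bar c$. The restriction of $h$ to $B_0$ is onto $C$, is essential, and has the obstruction $w$. By Lemma~\ref{outside}, $B_0\notin\mathcal Q$. But $B_0$ has at most $k$ generators, a contradiction.
\end{proof}

\begin{lemma}
\label{negative}
Suppose that $R$ has no clique of size $H$. Then for every $k\ge1$ there is a finite ai-semiring $B\notin\mathcal Q$ all of whose $k$-generated subsemirings lie in $\mathcal Q$.
\end{lemma}
\begin{proof}
Take $n>\max\{H,2^k\}$. Consider $C\times M^{n\times n}$, where the copies of $M$ are indexed by the pairs $(i,j)$ with $1\le i,j\le n$. Let $B$ be its subsemiring generated by the following elements:
\begin{itemize}
\item for each letter $a\in Y\cup\{\mathsf s\}\cup N$, the tuple with all entries $[a]$, again denoted by $a$;
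\item for $l=1,\dots,n$, the tuple $p_l$ with the entry $[\mathsf x]$ in $C$ and the entry $[\mathsf x_{\delta_{li}\delta_{lj}}]$ at $(i,j)$, where $\delta$ is the Kronecker symbol;
\item the tuple $u=(\tau,[J],\dots,[J])$.
\end{itemize}
Let $h$ be the projection of $B$ onto $C$. All entries of an element of $B$ have the same type, so $z=0$. By items 2) and 3) of Lemma~\ref{structure}, $\bar c=c$ for $c\in Y$, and $h^{-1}([\mathsf x])$ consists of the nonempty sums of the elements $p_l$.

The homomorphism $h$ is essential, with the given $u$ and with $u^*=J$. By Lemma~\ref{basic}.2), $p_l^2\le t_0$ for all $l$. So $y_l=y'_l=p_l$ is a derivation of length $n$. We claim that $\mathsf s\le t_n$. This is clear in $C$. At $(i,j)$, the sum $v_n$ contains letters with different first indices and letters with different second indices. By Lemma~\ref{basic}.2), if the entry of $t_n$ is admissible in a context $(\mathbf a,\mathbf b)$, then either all polynomials are admissible there, or $\mathbf a$ is empty and $\mathbf b$ is empty or lies in $\mathsf k_0G$. In both cases $\mathsf s$ is admissible in this context. Since $[\mathsf s]\in E$, we have an obstruction, and $B\notin\mathcal Q$ by Lemma~\ref{outside}.

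Now let $B_0\le B$ be $k$-generated. Since $M\in\mathcal Q$, we have $B_0\in\mathcal Q$ if $h(B_0)\ne C$, and also if the restriction of $h$ to $B_0$ has a lift. In view of Lemma~\ref{lift}, suppose that $h(B_0)=C$ and that $B_0$ contains an obstruction $y_1,y'_1,\dots,y_s,y'_s,b$. We derive a contradiction.

Put $V=\{l\mid p_l\in B_0\}$. The elements $p_l$ are distinct. As $[\mathsf x]$ is not a product, the elements of $B_0\cap h^{-1}([\mathsf x])$ are sums of generators of $B_0$. Hence $|V|\le2^k<n$. We use the following observation.
\begin{itemize}
\item[($*$)] If $p_i$ is not a summand of $v_j$ and $a\le t_j$, then the entry of $a\mathsf k_1$ at $(i,i)$ is given by an admissible polynomial.
\end{itemize}
Indeed, every summand of $v_j$ has the entry $[\mathsf x_{00}]$ at $(i,i)$, so the assertion holds for $a=t_j$.

Suppose that $p_i$ is a summand of $y_j$ or $y'_j$ but not of $v_{j-1}$. Apply ($*$) to $y_jy'_j\le t_{j-1}$. At $(i,i)$, all letters coming from $y_j$ and $y'_j$ have the same first index, so $y_j=y'_j=p_i$. Thus $v_s$ involves only the elements $p_l$ with $l\in V$.

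Write $b$ as a sum of products of generators of $B$. Some product $w$ in this sum satisfies $h(w)\in E$. So $w$ begins with $\mathsf s$, and its type has a single nonzero column. By ($*$) with $i\notin V$, we have $w\ne\mathsf s$. At each $(i,j)$ the product $w$ spells a nonnull word, with $J$ in place of $u$. This word is admissible because $w\le t_s$. It is not short, so it is unlocked.

A key ends at the first occurrence of $\mathsf f$. Hence one and the same prefix of $w$ spells a key at all pairs $(i,j)$. This prefix has the form $\mathsf s\,p_a\,w_1\cdots w_T\,\mathsf f$, where each $w_t$ is a sweep with generators $p_l$ in place of cell letters.

Let $i,j\ne a$. At $(i,j)$ the generator $p_a$ spells $\mathsf x_{00}$, so the marks of $w_t$ are the first occurrences of $p_i$ and $p_j$. By K1), each $p_i$ with $i\ne a$ occurs in every sweep. By K2), their first occurrences come in the same order in all sweeps. Let $\mathbf v_i$ be the word whose $t$th letter stands just before the first occurrence of $p_i$ in $w_t$. By K3), the words $\mathbf v_i$, taken in that order, form a clique of size $n-1\ge H$. This is the required contradiction.
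\end{proof}

\emph{Proof of Theorem}~\ref{main1}. Let $R$ be the relation which Theorem~\ref{main2} assigns to $\mathcal T$, and put $S(\mathcal T)=S_R$. If $\mathcal T$ does not halt then $S(\mathcal T)$ is finitely q-based by Lemma~\ref{positive}. If $\mathcal T$ halts, then by Lemma~\ref{negative} the quasi-identities of $S(\mathcal T)$ in $k$ variables do not define $\mathcal Q$ for any $k$, so there is no finite basis. Finally, the set of machines that do not halt is not recursively enumerable.\qed

\end{document}
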